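\documentclass{amsart}
\usepackage{amssymb}

\title{Rational curves on a cubic threefold via a filtered resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fano}{\mathbb{F}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Tc}{\mathcal{T}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Map}{Map}
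\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\begin{abstract}
Suppose $X$ is a smooth complex cubic threefold. We prove the homological
Cohen--Jones--Segal conjecture for $X$: once the multiple covers of lines are
discarded, the space of based rational curves of degree $d$ on $X$ has the
integral homology of a component of $\Omega^2X$ in a range that grows linearly
with $d$. The same holds for unbased curves, and for curves with finitely many
prescribed values. The proof compares algebraic and continuous sections of the
cone over $X$ through a resolution filtered by the number of base points.
\end{abstract}

\maketitle

\section{Introduction}

Recall that a \emph{based rational curve} on a pointed projective variety $X$ is
a pointed algebraic map $\PP^1\to X$. Forgetting the algebraic structure turns
such a curve into a point of $\Omega^2X$. Segal proved that when $X$ is a
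projective space, the curves of degree $d$ approximate a component of
$\Omega^2X$ in a range that grows with $d$ \cite{Seg79}. The
\emph{Cohen--Jones--Segal conjecture}, which goes back to \cite{CJS}, predicts
the same behavior for Fano varieties. We consider its homological form, as in
\cite{DLTT,Tan}.

Segal's theorem has been extended to Grassmannians, flag manifolds, toric
varieties, and certain other varieties with a dense orbit
\cite{Kir,BHMM,Gue,BHM}. Versions for del Pezzo surfaces of degree five and four
are proved in \cite{DT,DLTT}. All of these targets are rational. For
hypersurfaces, Browning and Sawin obtain information about stable cohomology
from the circle method, provided that the number of variables is exponentially
large in the degree \cite{BS}. Finally, the recent preprint \cite{RC} identifies
with $\Omega^2X$ a \emph{stabilization} of the space of based curves, for any
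rationally connected $X$ with a very general base point. Homological stability
is the further assertion that the individual spaces of curves approach such a
limit.

In this paper we prove homological stability, and identify the limit, when
$X\subset\PP^4$ is any smooth cubic threefold. Here $X$ is irrational \cite{CG}
and lies far outside the range of the circle method. Moreover, the statement
needs a correction. Six lines pass through a general point of $X$, and their
multiple covers form six extra connected components of the space of based
curves. They must be discarded, just as in Manin's conjecture \cite{LT}.

To state the result, fix a finite set $I_0\subset\PP^1$, possibly empty, and a
point $y_z\in X$ for each $z\in I_0$. Let $\Map_d(y)$ be the space of continuous
maps $f\colon\PP^1\to X$ of degree $d$ with $f(z)=y_z$ for $z\in I_0$. Let
$R_d(y)$ be the subspace of algebraic maps whose image is not contained in a
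line.

\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa$ such that, for every smooth complex cubic
threefold $X$ and all $I_0$ and $y$, the inclusion induces an isomorphism
\[
H_i(R_d(y);\Z)\xrightarrow{\ \cong\ }H_i(\Map_d(y);\Z)
\]
whenever $d\ge\kappa(i+|I_0|+1)$.
\end{theorem}

When $I_0$ is one point, $\Map_d(y)$ is a component of $\Omega^2X$, and we obtain
the conjecture for every choice of base point. For $i=0$ and $I_0=\emptyset$, the
conclusion follows from the description of the components of the space of curves
by Coskun and Starr \cite{CS}. As far as we know, no stability theorem for the
higher homology was available.

\begin{corollary}\label{cor:main}
If $I_0$ is one point and $d$ is large, then
$H_1(R_d(y);\Z)\cong\Z^{10}\oplus\Z/3$, and the Betti numbers of $R_d(y)$ begin
$1,10,55,265$.
\end{corollary}

To describe the proof, we allow base points, that is, we consider all solutions
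in polynomials of the equation of $X$. A Lefschetz argument shows that the
solutions with prescribed values at many scattered points satisfy homological
stability. Scattering the values is what makes the covers of lines negligible.
The stable spaces turn out to be acyclic: using the third intersection point of
a secant line, we show that they satisfy Segal's condition \cite{Seg74} and so
form a bar construction, whose realization is acyclic. It remains to remove the
base points, which we do with a resolution in the style of Vassiliev \cite{Vas}.
Here dimension counts just fail to give convergence, because $X$ has index two.
The missing estimate comes from the monodromy of the six lines.

The paper is organized as follows. Section~\ref{sec:background} collects facts
about lines and about constructible sheaves. In Section~\ref{sec:strategy} we
construct the filtered resolution, state three propositions about it, and deduce
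Theorem~\ref{thm:main} from them. Sections~\ref{sec:good} and~\ref{sec:local}
show that most solutions are well behaved and describe their neighborhoods.
Sections~\ref{sec:stable} and~\ref{sec:interpolation} prove the first
proposition, and Sections~\ref{sec:algebraic} and~\ref{sec:continuous} prove the
other two.

\bigskip
\noindent{\bf Notation}

\smallskip
Let $F$ be the equation of $X$, and let $B$ be the symmetric trilinear form with
$B(x,x,x)=F(x)$. The affine cone is $\hat X=\{F=0\}\subset\C^5$, and
$X^\circ=\hat X\setminus0$. We write $[x]\in X$ for the image of $x\in X^\circ$,
$\hat y\subset X^\circ$ for the fiber over $y\in X$, and $\hat\ell\subset\C^5$
for the plane over a line $\ell$. The variety of maps $\PP^1\to X$ of degree $d$
is $\Mor_d$. A map $f$ is \emph{$m$-free} if $H^1(\PP^1,f^*T_X(-m))=0$.

Chains $C_*$ and sheaves have coefficients in an arbitrary field $\Bbbk$, except
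in Section~\ref{sec:stable}. A complex \emph{vanishes below $c$} if its homology
$H_i=H^{-i}$ is zero for $i<c$. A map is a \emph{$c$-equivalence} if its cone
vanishes below $c+1$. The letter $\kappa$ denotes an absolute constant, which may
increase from one statement to the next.

\section{Background on lines and on depth}\label{sec:background}

In this section we record the standard facts that the proof uses. We begin with
the geometry of $X$, for which see \cite{CG}, and \cite[II.3]{Kol} for free
curves.

The threefold $X$ is unirational and contains no plane or quadric surface. The
space $X^\circ$ is $2$-connected \cite[Theorem 5.2]{Mil}. The lines on $X$ form a
smooth irreducible surface $\Fano$, with Albanese map
$\alpha\colon\Fano\to\Alb$. The tangent space of $\Alb$ can be identified with
$\C^5$ so that $d\alpha$ carries $T_\ell\Fano$ isomorphically onto $\hat\ell$. In
particular, $\Fano$ contains no rational curves.

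The lines through $[w]\in X$ correspond to the solutions in $\PP(\C^5/\C w)$ of
\begin{equation}\label{eq:lines}
B(v,w,w)=B(v,v,w)=F(v)=0.
\end{equation}
Let $X_0$ be the dense open set where there are six reduced solutions. For
general $w$ the first two equations define a smooth conic, because the Gauss map
is finite. The map from the universal line to $X$ is \'etale along every line
with trivial normal bundle. A general line has trivial normal bundle and misses
any given subset of codimension two. The closed set $Z_0\subset X$ of points that
lie on no line with trivial normal bundle is disjoint from a line, so it has
codimension at least two.

On $X_0$, let $\mathbb L$ be the local system freely generated by the six lines,
and let $\mathbb V$ be the kernel of the sum map $\mathbb L\to\Z$.

We turn to sheaves. A constructible complex on a variety has \emph{depth at least
$a$} if it lies in ${}^pD^{\ge a}$ for the middle perversity. The depth of a
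variety $Y$ is that of its constant sheaf, so a smooth variety of dimension $a$
has depth $a$. We write $\omega_Y$ for the dualizing complex. Thus
$C_*(Y,Y\setminus Z)\simeq R\Gamma_c(Z;\omega_Y)$ when $Z$ is closed.

\begin{lemma}\label{lem:depth}
Suppose $\Fc$ has depth at least $a$.
\begin{enumerate}
\item Its direct image under a locally closed immersion has depth at least $a$.
Its restriction to a subvariety defined by $r$ equations has depth at least $a-r$.
\item If $Z$ is closed, then $H^i_Z(\Fc)=0$ for $i<a-\dim Z$.
\item If $Y$ has depth at least $a$ and $\Ec$ is a sheaf on a locally closed
subvariety $Z$, then $R\Gamma_c(Z;\omega_Y\otimes\Ec)$ vanishes below $a-\dim Z$.
\item On a vector space, the global sections of a $\C^*$-equivariant
constructible complex are equivalent to its stalk at the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) are the exactness properties of the perverse $t$-structure and
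Artin vanishing \cite[\S\S1.4, 4.1]{BBD}. For (3), on a stratum of dimension $s$
the complex $\omega_Y$ vanishes below $a+s$, and $R\Gamma_c$ lowers homological
degree by at most $2s$. Part (4) follows by contracting to the origin.
\end{proof}

\section{Strategy and proof of the main theorem}\label{sec:strategy}

In this section we define the spaces that we compare and the resolution that
compares them. We then reduce Theorem~\ref{thm:main} to three propositions.

Let $P_d=H^0(\PP^1,\Oc(d))$. A coordinate $t$ identifies $P_d$ with the
polynomials of degree at most $d$. Define
\[
Q_d=\{x\in P_d^5\mid F(x)=0\},\qquad
\Lambda_d=\bigcup_{\ell\in\Fano}\hat\ell\otimes P_d\subset Q_d .
\]
Every nonzero $x\in Q_d$ has the form $pf$, where $p$ is a form of some degree
$j$, whose zeros are the zeros of $x$, and $f$ represents a point of
$\Mor_{d-j}$.

Let $\Cc$ be the space of continuous sections $x$ of $\Oc(d)^5$ with $F(x)=0$ and
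$x(z)\in\hat y_z$ for $z\in I_0$. Let $V=\Cc\cap(Q_d\setminus\Lambda_d)$. It is
open in a variety defined by $3d+1-|I_0|$ equations in a vector space of
dimension $5d+5-4|I_0|$. Hence
\begin{equation}\label{eq:depth}
V\text{ has depth at least }2d+4-3|I_0|.
\end{equation}
For $Y=V$ or $\Cc$ and closed $K\subset\PP^1$, let $Y_K$ be the open subspace of
sections with no zero on $K$. Since $\hat X$ is contractible, evaluation gives a
weak equivalence
\begin{equation}\label{eq:evaluation}
\Cc_S\simeq\prod_{z\in I_0}\hat y_z\times(X^\circ)^S
\end{equation}
for every finite set $S$ disjoint from $I_0$. Our first proposition says that
algebraic sections behave in the same way.

\begin{proposition}\label{prop:interpolation}
For finite $S\subset\PP^1$, the inclusion $V_S\to\Cc_S$ is a $c$-equivalence if
$d\ge\kappa(c+|I_0|+|S|+1)$.
\end{proposition}

To pass from finite sets to $\PP^1$, let $\Bc_k(K)$ be the space of probability
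measures supported on at most $k$ points of $K$. The space $\Bc_k=\Bc_k(\PP^1)$
is compact of dimension $3k-1$. For closed $A\subset\Bc_k$, let $Y[A]$ be the
open set of sections that do not vanish identically on the support of any member
of $A$. Let $\Tc_Y$ be the complex of sheaves on $\Bc_k$ associated to the
presheaf $O\mapsto C_*(Y,Y[\overline O])$. Its stalk at a measure with support
$S$ is
\begin{equation}\label{eq:stalk}
C_*\Bigl(Y,\ \bigcup_{z\in S}Y_{\{z\}}\Bigr).
\end{equation}
Since $Y[\Bc_k(K)]=Y_K$, there is a map, natural in $Y$ and $K$,
\[
\theta_K\colon C_*(Y,Y_K)\longrightarrow R\Gamma(\Bc_k(K);\Tc_Y).
\]
The other two propositions say that these approximations converge as $k$ grows.

\begin{proposition}\label{prop:algebraic}
Suppose $k\ge|I_0|+2$ and $d\ge\kappa k$. For $Y=V$, the cone of
$\theta_{\PP^1}$ vanishes below $k/2-3|I_0|$.
\end{proposition}

\begin{proposition}\label{prop:continuous}
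For $Y=\Cc$, the cone of $\theta_{\PP^1}$ vanishes below $k$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $k=2i+6|I_0|+10$ and $c=i+3k+5$. By Proposition~\ref{prop:interpolation} and
Mayer--Vietoris, the map $\Tc_V\to\Tc_\Cc$ is a $c$-equivalence on every stalk
\eqref{eq:stalk}. Global sections lose at most $3k-1$ degrees, so the cone of
$R\Gamma(\Bc_k;\Tc_V)\to R\Gamma(\Bc_k;\Tc_\Cc)$ vanishes below $i+5$. So do the
cones in Propositions~\ref{prop:algebraic} and~\ref{prop:continuous}. Since
$V\to\Cc$ is also a $c$-equivalence, $V_{\PP^1}\to\Cc_{\PP^1}$ is an
$(i+2)$-equivalence.

Now $V_{\PP^1}\to R_d(y)$ is a principal $\C^*$-bundle, and
$\Cc_{\PP^1}\to\Map_d(y)$ is a principal bundle for the group
$\Map(S^2,\C^*)\simeq\C^*$. Taking homotopy orbits shows that
$R_d(y)\to\Map_d(y)$ is an $(i+2)$-equivalence. This holds over every field, and
the theorem follows.
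\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A component of $\Omega^2X$ is equivalent to $\Omega^2X^\circ$. The Gysin sequence
gives $\pi_3X^\circ=H_3X^\circ=\Z^{10}\oplus\Z/3$, and the Betti numbers of
$X^\circ$ are $1,0,0,10,10,0,0,1$. Hence $\pi_3$, $\pi_4$, $\pi_5$ have ranks
$10$, $10$, $45$. The rational homology of $\Omega^2X^\circ$ is the free graded
commutative algebra on its rational homotopy.
\end{proof}

\section{Good solutions}\label{sec:good}

The goal of this section is to show that, apart from covers of lines, badly
behaved curves have large codimension. The use of weak positivity for such
estimates is modeled on work of Lehmann, Riedl, and Tanimoto \cite{LRT}.

\begin{lemma}\label{lem:thin}
Let $W\subset\Mor_d$ be a constructible set of maps whose images are not
contained in lines. If the union of their graphs is not dense in
$\PP^1\times X$, then $\dim W\le\frac32d+2$.
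\end{lemma}

\begin{proof}
We may assume that $W$ is irreducible and not a point. Let
$\rho\colon\mathcal Y\to\PP^1$ be a resolution of the closure of the union of the
graphs. General members of $W$ lift to a dominant family of sections $\sigma$.
The general fiber $Y$ of $\rho$ is therefore connected, of dimension one or two.
A general $\sigma$ has globally generated normal bundle, so
\[
\dim W\le-K_{\mathcal Y/\PP^1}\cdot\sigma+2 .
\]

Suppose the image of $Y$ in $X$ were covered by lines. It is not a plane or a
quadric, so it would contain a unique line through a general point. The resulting
rational map $\mathcal Y\dashrightarrow\Fano$ would be constant along $\sigma$,
and a general member of $W$ would lie in a line. So the image is not covered by
lines.

Let $H$ be the hyperplane class. We claim that $K_Y+\frac32H$ is
pseudo-effective. This is clear for a curve. For a surface, run the minimal model
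program for this divisor. A contracted $(-1)$-curve has $H$-degree zero, so $H$
descends. The program cannot end with a $\PP^1$-bundle or with $\PP^2$, since the
fibers or the lines would have $H$-degree one. This proves the claim.

Thus $K_Y+aH$ is big for rational $a>\frac32$. Choose
$\Delta\sim_{\mathbb Q}aH$ on $\mathcal Y$ with smooth support and small
coefficients. Campana's theorem \cite[Theorem 4.13]{Cam} says that
$\rho_*\Oc(n(K_{\mathcal Y/\PP^1}+\Delta))$ is weakly positive for sufficiently
divisible $n$. A nonzero weakly positive bundle on $\PP^1$ has a section.
Intersecting with $\sigma$ gives $-K_{\mathcal Y/\PP^1}\cdot\sigma\le ad$.
\end{proof}

A component of $\Mor_d$ whose graphs are dense contains a free curve and has
dimension $2d+3$. The maps into lines also depend on at most $2d+3$ parameters.
The lemma therefore recovers the bound $\dim\Mor_d\le2d+3$ of \cite{CS}.

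\begin{lemma}\label{lem:free}
The maps in $\Mor_d$ that are not $m$-free, and do not land in a line, form a set
of dimension at most $\frac32d+3m+2$.
\end{lemma}

\begin{proof}
Let $W$ be a smooth irreducible family of such maps. Let $r_l$ be the generic
rank of the evaluation $W\to X^l$ at $l$ general points. Since $f^*T_X$ has a
summand of degree at most $m-2$, we have $r_m<3m$. Hence $r_{l+1}-r_l\le2$ for
some $l<m$. A component of a general fiber of $W\to X^l$ has dimension at least
$\dim W-3m$, and its graphs are not dense. Apply Lemma~\ref{lem:thin}.
\end{proof}

We say that $f\colon\PP^1\to X$ has \emph{large monodromy} if it meets $X_0$ and
$H_0(f^{-1}X_0;f^*\mathbb V)=0$. This condition is constructible, by generic
topological triviality.

\begin{lemma}\label{lem:monodromy}
For $m\ge2$, the $m$-free maps in $\Mor_d$ without large monodromy form a set of
dimension at most $\max(2d+3-m,\ \frac32d+m+7)$.
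\end{lemma}

\begin{proof}
These maps do not land in lines. Those that miss $X_0$ are covered by
Lemma~\ref{lem:thin}. Evaluation at $m$ distinct points is a submersion at an
$m$-free map. Since $Z_0$ has codimension at least two, the maps that send $m$
points into $Z_0$ form a set of dimension at most $2d+3-m$.

Let $f$ be one of the remaining maps, with monodromy group $G\subset\mathfrak S_6$.
We claim that there is a connected cover $\Gamma\to\PP^1$ of degree at most
three, with fewer than $m$ branch points, over which the monodromy is
intransitive. If $G$ is intransitive, take $\Gamma=\PP^1$. Otherwise the
coinvariants of $\mathbb V$ are the cokernel of $H_1(G')\to H_1(G)$, where $G'$
is a stabilizer. So $G'$ lies in a normal subgroup of index two or three, which
is intransitive, and we let $\Gamma$ be the corresponding cover. If
$f(z)\notin Z_0$, the local monodromy at $z$ fixes a line, so $\Gamma$ is
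unbranched over $z$. This proves the claim.

Choose an orbit of $r\le3$ lines over $\Gamma$. Adding their images under
$\alpha$ gives a morphism $\psi\colon\Gamma\to\Alb$. Up to translation, a fixed
curve has countably many maps to $\Alb$. The pairs $(\Gamma,\psi)$ thus lie in
countably many families of dimension at most $m+5$. By Lemma~\ref{lem:thin}, it
suffices to show that the maps $f$ with a fixed $(\Gamma,\psi)$ do not have dense
graphs.

For this it is enough that the locally defined map
$y\mapsto\sum_{h=1}^r\alpha(\ell_h(y))$ is nonconstant near a general point
$y=[w]$. Modulo $w$, its differential is $\sum\lambda_h\otimes v_h$, where the
$\lambda_h$ are nonzero covectors and the $v_h$ are distinct solutions of
\eqref{eq:lines}. Three points on a smooth conic are linearly independent, so the
differential is nonzero.
\end{proof}

\begin{definition}
A nonzero point $x=pf$ of $Q_d$ is \emph{$n$-good} if $\deg p\le n$ and $f$ is
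$5n$-free with large monodromy.
\end{definition}

\begin{proposition}\label{prop:good}
If $n\ge1$ and $d\ge\kappa n$, the points of $Q_d\setminus\Lambda_d$ that are not
$n$-good form a constructible set of dimension at most $2d+4-n$.
\end{proposition}

\begin{proof}
A form $p$ of degree $j$ contributes $j+1$ parameters. If $j>n$, use
$\dim\Mor_{d-j}\le2(d-j)+3$. If $j\le n$, use Lemmas~\ref{lem:free}
and~\ref{lem:monodromy} with $m=5n$.
\end{proof}

\section{The local structure of $Q_d$}\label{sec:local}

In this section we show that near a good point the different zeros deform
independently. The first lemma is a global form of Drinfeld's finite-dimensional
model for arc spaces \cite{Dri}. The second identifies the model at a general
zero.

Throughout, $\xi=pf$ is a nonzero point of $Q_d$, $j=\deg p$, and $A\subset\PP^1$
is a finite set containing the zeros of $p$. We assume that $f$ is
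$(|A|+3j)$-free. This holds if $\xi$ is $n$-good and $|A|\le2n$.

\begin{lemma}\label{lem:product}
There are analytic germs $\Mc_a$ and an isomorphism of germs
\[
(Q_d,\xi)\times\C^\nu\cong\prod_{a\in A}\Mc_a\times\C^{\nu'}
\]
such that the vanishing of $x(a)$, and the point $[x(a)]$ when $x(a)\ne0$, depend
only on the coordinate in $\Mc_a$. If $\xi(a)\ne0$, then $\Mc_a$ is a germ of
$X^\circ$ and $[x(a)]$ is the image of that coordinate in $X$.
\end{lemma}

\begin{proof}
Choose $t$ so that $A\subset\C$, and let $j_a$ be the order of $p$ at $a$. Choose
$n_a\in\C^5$ with $B(n_a,f(a),f(a))\ne0$. For a monic polynomial $q_a$ near
$(t-a)^{2j_a}$, put
\[
\Nc_a=(t-a)\,q_a\bigl(q_a\,\C[t]^5+\C[t]\,n_a\bigr).
\]
The pairs $(q_a,\bar x)$ with $\bar x\in\C[t]^5/\Nc_a$ form a manifold
$\mathcal A_a$. Let $\Mc_a\subset\mathcal A_a$ be the germ at the class of $\xi$
defined by
\[
q_a\mid B(n_a,\bar x,\bar x),\qquad (t-a)\,q_a^2\mid F(\bar x).
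\]
Taylor's formula shows that these conditions do not depend on the representative
of $\bar x$.

Put $\Pi=\prod_a(t-a)q_a^2$, of degree $|A|+4j$. Let $u$ range over the
polynomials near $1$ of degree less than $\deg\Pi$. For $x\in P_d^5$ near $\xi$,
define
\[
\Psi(x,q,u)=\Bigl((q_a,\ ux\bmod\Nc_a)_{a\in A},\ \lfloor F(x)/\Pi\rfloor\Bigr)
\in\prod_a\mathcal A_a\times P_{3d-\deg\Pi},
\]
where $\lfloor\ \rfloor$ is the quotient in polynomial division. A point maps
into $\prod\Mc_a\times0$ exactly when $F(x)=0$ and each $q_a$ is the Weierstrass
polynomial of $B(n_a,x,x)$ near $a$. The preimage of $\prod\Mc_a\times0$ is
therefore $Q_d\times\{u\}$, and it suffices to show that $\Psi$ is a submersion.

We may fix $q$. Freeness gives $d\ge\deg\Pi-1$, so the first component of $\Psi$
is submersive. Let $\Nc\subset\Oc(d)^5$ be the subsheaf determined by the
$\Nc_a$, and let $\Nc'=\Nc+\Oc\xi$. On the kernel of the differential of the
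first component, $\delta x$ ranges over all of $H^0(\Nc')$. The differential of
the second component is induced by the surjection of sheaves
\[
\Nc'\longrightarrow\Oc(3d-\deg\Pi),\qquad
\delta x\longmapsto3B(\delta x,\xi,\xi)/\Pi .
\]
So we need its kernel to have no $H^1$. Let $\mathcal K\subset\Oc(d)^5$ be the
kernel of $B(-,f,f)$, which is an extension of $f^*T_X(j)$ by $\Oc(j)f$. The
kernel in question contains $\Oc\xi+\Pi\mathcal K$ with finite colength. This
last sheaf is an extension of $f^*T_X(-|A|-3j)$ by $\Oc$, and so has no $H^1$.
\end{proof}

Call a zero $a$ of $\xi$ \emph{ordinary} if it is simple and $f(a)\in X_0$.
Suppose $a_1,\dots,a_s\in\C$ are ordinary zeros. Write
$\xi=\prod(t-a_r)\,\xi'$, and define
\[
\iota\colon Q_{d-s}\times\C^s\to Q_d,\qquad
\iota(x',z)=\prod_r(t-z_r)\,x'.
\]

\begin{lemma}\label{lem:ordinary}
Let $Y_r$ be a wedge of six complex discs indexed by the lines through $f(a_r)$.
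There is a homeomorphism of germs
\[
(Q_d,\xi)\times\C^\nu\cong
Y_1\times\dots\times Y_s\times(Q_{d-s}\times\C^s,(\xi',a))\times\C^\nu
\]
that agrees with $\iota$ over the origin of $\prod Y_r$. A section $x$ has a zero
near $a_r$ exactly when its coordinate in $Y_r$ is zero. For $a\in A$ with
$\xi(a)\neq0$, the point $[x(a)]$ does not depend on the coordinates in the
$Y_r$.
\end{lemma}

\begin{proof}
Choose hyperplanes $H_r\subset\C^5$ not containing $f(a_r)$. Every $x\in P_d^5$
near $\xi$ is uniquely of the form $\prod(t-z_r)\,\tilde x$, with
\[
\tilde x=x'+\sum_r\frac{v_r}{t-z_r},\qquad x'\in P_{d-s}^5,\quad v_r\in H_r,
\]
and with $z_r$ near $a_r$. It has a zero near $a_r$ exactly when $v_r=0$. Expand
$\tilde x=v_r/(t-z_r)+w+w'(t-z_r)+\cdots$. Then $F(\tilde x)$ is regular at $z_r$
exactly when
\[
F(v_r)=B(v_r,v_r,w)=B(v_r,w,w)+B(v_r,v_r,w')=0 .
\]
Substitute $v_r=\sigma_r\bar v_r$ and divide by powers of $\sigma_r$. When all
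$\sigma_r$ vanish, we obtain the system \eqref{eq:lines} for each $\bar v_r$, and
it has six transverse solutions. By the implicit function theorem, the locus
where $F(\tilde x)$ is a polynomial is parametrized by
$\prod Y_r\times\{(x',z)\}$, holomorphically on each branch. The branches of
$Y_r$ are labeled by the limiting directions of $v_r$, that is, by lines.

On this locus, define $\Psi$ as in the previous proof, using $\tilde x$ and the
set $A\setminus\{a_1,\dots,a_s\}$. Over the origin of $\prod Y_r$ it is the
submersion belonging to $\xi'$. The implicit function theorem, with parameters in
$\prod Y_r$, gives a change of coordinates that makes $\Psi$ independent of those
parameters.
\end{proof}

\section{Polynomial maps to the cone}\label{sec:stable}

In this section we let the degree tend to infinity. Let $\Pc=\bigcup_dQ_d$ be the
space of polynomial maps $\C\to\hat X$. For a nonempty finite set $S\subset\C$,
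let $\Pc_S$ be the subspace of maps with no zero on $S$. Homology is integral in
this section. Our goal is the following analogue of Gaitsgory's contractibility
theorem for rational maps \cite{Gai}.

\begin{theorem}\label{thm:stable}
The map $\ev\colon\Pc_S\to(X^\circ)^S$ is locally fiber homotopy trivial, and its
fibers are acyclic.
\end{theorem}

The tool is the classical composition law of a cubic \cite{Man}, which is put to
a related use in \cite{KZ}. For $x,y\in\hat X$, define
\[
x*y=B(x,y,y)\,x-B(x,x,y)\,y .
\]
Direct calculation gives $x*y\in\hat X$ and
\begin{equation}\label{eq:star}
y*x=-x*y,\qquad (x*y)*y=B(x,y,y)^3\,x .
\end{equation}
We also use repeatedly that the scalar polynomials with prescribed values on $S$
form a convex set.

\begin{lemma}\label{lem:fibration}
The map $\ev$ is locally fiber homotopy trivial.
\end{lemma}

\begin{proof}
Unirationality gives a dominant morphism $\C^4\to\hat X$. By Lagrange
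interpolation, $\ev$ has local sections near a general point of $(X^\circ)^S$.
Fix $y^0\in(X^\circ)^S$ and choose $w\in(X^\circ)^S$ general. The map
$w_z\mapsto w_z*y^0_z$ is dominant by \eqref{eq:star}. So for $y$ near $y^0$ we
can choose $b\in\Pc$, continuously in $y$, with $b(z)=w_z*y_z$ for $z\in S$.

By \eqref{eq:star}, $y_z*b(z)$ is a nonzero multiple of $w_z$, and $w_z*b(z)$ is
a nonzero multiple of $y_z$. After multiplication by interpolating scalar
polynomials, $x\mapsto x*b$ therefore gives maps in both directions between
$\ev^{-1}(y)$ and $\ev^{-1}(w)$. Each composite has the form $x\mapsto h_xx$,
where the scalar polynomial $h_x$ equals $1$ on $S$. It is homotopic to the
identity by convexity, continuously in $y$.
\end{proof}

Choose $a,b\in X^\circ$ so that $[a]$, $[b]$, and $[e]$ are distinct, where
$e=a*b\ne0$. It remains to study the fibers $\Phi_S=\ev^{-1}(e,\dots,e)$. If $S$
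is a point, $\Phi_S$ is contractible by rescaling $t$. Composing with
interpolating polynomials makes $S\mapsto\Phi_S$ a contravariant functor from
nonempty finite sets to the homotopy category.

Define
\[
\mu(x,x')=\lambda\,(x*b)*(x'*a),\qquad \delta(w,x')=(w*(x'*a))*b,
\]
with $\lambda\in\C^*$ chosen so that $\mu(e,e)=e$. Write $\doteq$ for equality up
to a homogeneous scalar polynomial factor that is nonzero when all arguments
equal $e$. Then \eqref{eq:star} gives
\begin{equation}\label{eq:loop}
\mu(x,e)\doteq x,\quad \mu(e,x)\doteq x,\quad
\delta(\mu(x,x'),x')\doteq x,\quad \mu(\delta(w,x'),x')\doteq w .
\end{equation}
There is a symmetric operation $\delta'$ that recovers the second argument of
$\mu$. In particular, $\mu$ makes $\Phi_S$ an $H$-space, naturally in $S$. The
next lemma is Segal's condition for the functor $\Phi$.

\begin{lemma}\label{lem:segal}
If $S=S_1\cup S_2$ and $S_1\cap S_2$ is one point, then the inclusions induce a
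weak equivalence $\Phi_S\to\Phi_{S_1}\times\Phi_{S_2}$.
\end{lemma}

\begin{proof}
Assume that the common point is $0$, and let $\rho_h\colon S\to S_h$ collapse the
other subset to $0$. The map $(x_1,x_2)\mapsto\mu(\rho_1^*x_1,\rho_2^*x_2)$ is a
homotopy section. It suffices to show that every family $x$ in $\Phi_S$,
parametrized by a finite complex, factors through this section up to homotopy.

We first relax the definition of a family. Fix a small contractible neighborhood
$O$ of $[e]$ in $X$. Suppose a compact family in $\Pc_S$ has $[x(z)]\in O$ for
all $z\in S$. Rescaling and Lemma~\ref{lem:fibration} turn it into a homotopy
class $\langle x\rangle$ of families in $\Phi_S$. The class is unchanged by
homotopies of such families, and by scalar factors that are nonzero on $S$. So we
may also allow denominators that are nonzero on $S$. If a rational function
$\phi$ carries $S'$ into $S$, then
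$\langle x\circ\phi\rangle=\phi^*\langle x\rangle$; to see this, normalize the
denominator of $\phi$ to be $1$ on $S'$ and apply convexity to numerator and
denominator. Finally, $\langle\ \rangle$ commutes with $\mu$ on families whose
values lie in a sufficiently small neighborhood of $[e]$.

Now take $\phi(t)=\epsilon(t+t^{-1})$ with $\epsilon$ small, and put
$w=x\circ\phi$. Lift $S$ along $\phi$ by sending $0$ to $\sqrt{-1}$, the rest of
$S_1$ outside the unit circle, and the rest of $S_2$ inside. We identify $S$ with
its lift, so that $\langle w\rangle=\langle x\rangle$.

On the unit circle, $w$ is uniformly close to $e$ in the algebra of absolutely
convergent Fourier series. Work in a chart of $X^\circ$ at $e$. Both partial
derivatives of $\mu$ at $(e,e)$ are invertible by \eqref{eq:loop}, and the
algebra is the direct sum of its nonnegative and negative parts. The inverse
function theorem gives a factorization
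\[
w=\mu(u,v)\quad\text{on }|t|=1,
\]
continuous in the parameters. Here $u$ is holomorphic and close to $e$ on
$|t|\le1$, and $v$ is holomorphic and close to $e$ on $|t|\ge1$, including
$\infty$.

By \eqref{eq:loop}, $\delta(w,v)=gu$ on the circle, where the scalar $g$ is close
to a nonzero constant. Split $\log g$ to write $g=g_+g_-$, with units $g_+$ and
$g_-$ on the inner and outer discs. Then $g_+u$ and $g_-^{-1}\delta(w,v)$ glue to
an entire map with a pole of bounded order at $\infty$. Thus they define a family
of polynomial maps $x_1$. Symmetrically, $v$ and $\delta'(w,u)$ define a family
$x_2$ of polynomial maps in $t^{-1}$. Applying \eqref{eq:loop} on each side of
the circle shows that $\mu(x_1,x_2)$ is $w$ times a scalar Laurent polynomial
that is nonzero on $S$. Both $[x_1]$ and $[x_2]$ are close to $[e]$ on $S$. Hence
$\langle x\rangle=\mu(\langle x_1\rangle,\langle x_2\rangle)$.

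In fact $[x_1]$ is close to $[e]$ on the entire inner disc. Compose $x_1$ with
polynomials that fix $S_1$ and slide the points of $S_2$ to $\sqrt{-1}$ within
that disc. This shows that $\langle x_1\rangle$ is in the image of $\rho_1^*$.
Likewise $\langle x_2\rangle$ is in the image of $\rho_2^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Write $\Phi=\Phi_{\{0,1\}}$. By Lemma~\ref{lem:segal},
$\Phi_S\simeq\Phi^{|S|-1}$. Suppose $\Phi$ is not acyclic, and let $i$ be the
least degree with $\tilde H_i(\Phi)\ne0$. Since $X^\circ$ is simply connected,
the first relative homology group of $\Pc_S\to(X^\circ)^S$ is $\tilde H_i(\Phi_S)$,
in degree $i+1$.

The open sets $\Pc_{\{z\}}$, for $z\in\Z$, cover $\Pc\setminus0$, and their
intersections are the $\Pc_S$. The space $\Pc\setminus0$ is acyclic, because
Lemma~\ref{lem:depth} shows that $Q_d\setminus0\to Q_d\simeq*$ is a
$(2d+3)$-equivalence over every field. The homotopy colimit of the spaces
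$(X^\circ)^S$ is an infinite join, and is contractible. So the relative
Mayer--Vietoris spectral sequence converges to zero. In its lowest row, the term
indexed by singletons vanishes, and the term indexed by pairs can be hit only by
$d^1$. Therefore
\begin{equation}\label{eq:cech}
d_0-d_1+d_2\colon\bigoplus_{|S|=3}\tilde H_i(\Phi_S)\longrightarrow
\bigoplus_{|S|=2}\tilde H_i(\Phi_S)
\end{equation}
is surjective. We use the order of $\Z$ to identify each summand on the right
with $\tilde H_i(\Phi)$.

If $i>0$, then $H_i(\Phi_{\{0,1,2\}})$ is spanned by the images of the two
degeneracies, by Lemma~\ref{lem:segal}. It follows that $d_1=d_0+d_2$ as maps to
$H_i(\Phi)$. Thus the sum map to $H_i(\Phi)$ is a nonzero surjection that kills
the image of \eqref{eq:cech}, a contradiction. If $i=0$, then
Lemma~\ref{lem:segal} says that $S\mapsto\pi_0\Phi_S$ is the nerve of a group
$\pi_0\Phi$. This group is abelian, because $\mu$ is a unital homomorphism. The
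same argument now applies to the sum of the canonical surjections
$\tilde H_0(\Phi)\to\pi_0\Phi$.
\end{proof}

\section{Interpolation in finite degree}\label{sec:interpolation}

In this section we prove Proposition~\ref{prop:interpolation}. We first treat
sections with many prescribed values, and then let the values vary.

For a line $\ell$, let $D_\ell\subset X$ be the union of the lines that meet
$\ell$. A general line misses $\ell$, so $\dim D_\ell\le2$. Let $S$ be a set of
$N\ge1$ points disjoint from $I_0$. We call $(y_z)\in X^S$ \emph{scattered} if no
$D_\ell$ contains $y_z$ for more than $N/8$ of the indices $z$. The tuples that
are not scattered form a closed set of codimension at least $N/8-2$.

Fix a scattered tuple, put $I=I_0\sqcup S$, and choose $t$ with $I\subset\C$.
Define
\[
U_d=\{x\in Q_d\mid x(z)\in\hat y_z\text{ for all }z\in I\}.
\]
It is disjoint from $\Lambda_d$. As in \eqref{eq:depth}, it has depth at least
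$a=2d+4-3|I|$. The closure of $U_d$ may meet $\Lambda_d$, but only in large
codimension.

\begin{lemma}\label{lem:closure}
If $d\ge2N$, then $\dim(\overline U_d\cap\Lambda_d)\le2d+4-\frac72N$.
\end{lemma}

\begin{proof}
Suppose $x\in\hat\ell\otimes P_d$ is a limit of points $x_h\in U_d$, and suppose
$y_z\notin D_\ell$. We claim that $x$ vanishes to order at least two at $z$.
Write $x_h(z)=\lambda_hw$ for a fixed $w\in\hat y_z$. Since $y_z\notin\ell$, we
have $x(z)=0$ and $\lambda_h\to0$. For every $\tau\in\C$,
\[
\lambda_h^{-1}x_h(z+\lambda_h\tau)\longrightarrow w+\tau\,\dot x(z),
\]
so the limit lies in $\hat X$. If $\dot x(z)\ne0$, this is a line joining $y_z$
to $\ell$, which is excluded. The claim holds at $7N/8$ or more points of $S$, so
the dimension is at most $2+2(d+1-\frac74N)$.
\end{proof}

\begin{lemma}\label{lem:stability}
If $N\ge6|I_0|+2c+14$ and $d\ge\kappa N$, then $U_d\to\prod_{z\in I}\hat y_z$ is
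a $c$-equivalence.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:stable}, the map $\bigcup_dU_d\to\prod\hat y_z$ is a homology
isomorphism. It therefore suffices to show that $H^i(U_d)\to H^i(U_{d-1})$ is an
isomorphism for $i\le c$ and $d\ge\kappa N$.

Let $L\subset P_d^5$ be the subspace of sections that vanish at $\infty$. It has
codimension five, and $U_d\cap L=U_{d-1}$. Let $\Fc$ be the direct image in
$P_d^5$ of the constant sheaf on $U_d$, and let $\Fc'$ be the direct image in $L$
of the constant sheaf on $U_{d-1}$. By Lemma~\ref{lem:depth}(4),
\[
H^*(U_d)=H^*(P_d^5;\Fc)=H^*(L;\Fc|_L),
\]
and the map that we are studying is induced by $\Fc|_L\to\Fc'$. Both of these
complexes have depth at least $a-5$.

Put $n=3|I|+c+7$. Let $\Xi$ be the closure of the set of points of
$\overline U_d$ that are not $n$-good. By Proposition~\ref{prop:good} and
Lemma~\ref{lem:closure}, $\dim\Xi\le a-c-7$. By Lemma~\ref{lem:depth}(2),
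removing $\Xi$ does not change the cohomology of either complex in degrees at
most $c$.

At a point of $(\overline U_d\cap L)\setminus\Xi$, apply
Lemma~\ref{lem:product}, with $A$ the union of $I$ and the zeros. The conditions
that define $U_d$ involve only the factors $\Mc_z$ with $z\in I$. The condition
that defines $L$ involves only $\Mc_\infty$. An analytic germ is contractible, so
$U_d$ and $U_d\cap L$ have the same cohomology in small neighborhoods of the
point. Hence $\Fc|_L\to\Fc'$ is an equivalence outside $\Xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:interpolation}]
We may assume that $S$ is disjoint from $I_0$. Write
$T_S=\prod_{I_0}\hat y_z\times(X^\circ)^S$. By \eqref{eq:evaluation}, we must
show that $V_S\to T_S$ is a $c$-equivalence.

First suppose that $|S|\ge N_0=24|I_0|+8c+40$. Put $n=3|I|+c+2$, and let
$M\subset X^S$ be the open set of scattered tuples. Let $G\subset V_S$ be the
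part lying over $M$, with the closure of the points that are not $n$-good
removed. By Lemma~\ref{lem:product}, near an $n$-good point the evaluation to
$X^S$ becomes a projection after multiplying the source by a disc. This is true
on $Q_d$ as well as on $V$. Together with Proposition~\ref{prop:good}, it gives
\[
\dim(V_S\setminus G)\le2d+4-3|I_0|-c-2 .
\]
So $G\to V_S$ is a $c$-equivalence by \eqref{eq:depth} and
Lemma~\ref{lem:depth}(3). The inclusion $T_S|_M\to T_S$ is one as well.

A fiber of $G\to M$ is the complement in $U_d$ of a closed set of dimension at
most $a-c-2$. By Lemmas~\ref{lem:depth}(3) and~\ref{lem:stability}, the map
$G\to T_S|_M$ is a $c$-equivalence on every fiber over $M$. For a map
$g\colon G\to M$ that is locally a projection in the sense above, the stalks of
$Rg_!\omega_G\otimes\omega_M^{-1}$ are the chain complexes of the fibers,
naturally in $G$. Also $C_*(G)=R\Gamma_c(M;Rg_!\omega_G)$. It follows that
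$G\to T_S|_M$ is a $c$-equivalence, and hence so is $V_S\to T_S$.

For general $S$, put $r=3|I_0|+c+2$ and choose a set $S'$ of $N_0+r$ further
points. Let $\Omega\subset\hat X^{S'}$ be the set of tuples with at most $r$ zero
coordinates, and let $V'\subset V_S$ be its preimage. Then $V'$ is covered by the
open sets $V_{S\cup S''}$, where $S''\subset S'$ and $|S''|\ge N_0$. This cover is
closed under intersections, and there is a matching cover of $T_S\times\Omega$.
By the first case and Mayer--Vietoris, $V'\to T_S\times\Omega$ is a
$c$-equivalence. A point of $V_S\setminus V'$ has more than $r$ zeros, so that set
has dimension less than $2d+4-r$. The complement of $\Omega$ in the contractible
complete intersection $\hat X^{S'}$ has codimension $4(r+1)$. By
Lemma~\ref{lem:depth}, both $V'\to V_S$ and $\Omega\to*$ are $c$-equivalences.
\end{proof}

\section{Convergence for algebraic sections}\label{sec:algebraic}

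In this section we prove Proposition~\ref{prop:algebraic}. Each additional zero
adds one to the codimension, but it also costs one degree in the resolution. The
following lemma supplies the gain that we need. Here $\Conf_s$ denotes the space
of ordered configurations.

\begin{lemma}\label{lem:configuration}
Let $\mathbb A_1,\dots,\mathbb A_s$ be local systems on a connected noncompact
Riemann surface $\Gamma$. If $u$ of them have $H_0(\Gamma;\mathbb A_r)=0$, then
$C_*(\Conf_s\Gamma;\boxtimes_r\mathbb A_r)$ vanishes below $u/2$.
\end{lemma}

\begin{proof}
We use induction on $s$ and the fibration that forgets $z_s$. The fiber has
homology with coefficients in $\mathbb A_s$ only in degrees $0$ and $1$. In
degree $0$ it is the constant system $H_0(\Gamma;\mathbb A_s)$. In degree $1$ it
is an extension of a constant system by $\bigoplus_{r<s}\mathbb A_s(z_r)$. In the
degree $1$ row we therefore drop the last factor, and possibly replace one
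$\mathbb A_r$ by $\mathbb A_r\otimes\mathbb A_s$. This lowers $u$ by at most two.
The degree $0$ row either vanishes or has the same value of $u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:algebraic}]
Let $\Sigma=V\setminus V_{\PP^1}$. Let $\tilde\Sigma\subset\Sigma\times\Bc_k$ be
the closed set of pairs in which the section vanishes on the support of the
measure, and let $\pi\colon\tilde\Sigma\to\Sigma$ be the projection. For closed
$A\subset\Bc_k$, pullback along $\pi$ gives a natural map
\[
C_*(V,V[A])=R\Gamma_c(V\setminus V[A];\omega_V)\longrightarrow
R\Gamma_c(\tilde\Sigma|_A;\pi^*\omega_V),
\]
which is an equivalence when $A$ is a point. So the target of $\theta_{\PP^1}$ is
$R\Gamma_c(\tilde\Sigma;\pi^*\omega_V)$. The fiber of $\pi$ over $x$ is the
$(k-1)$-skeleton of the simplex spanned by the zeros of $x$. Hence the cone of
$\theta_{\PP^1}$ is
\[
R\Gamma_c(\Sigma;\omega_V\otimes\Ec)[1-k],\qquad \Ec=R^{k-1}\pi_*\Bbbk,
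\]
and $\Ec$ is supported on sections with more than $k$ zeros. It suffices to
filter $\Sigma$ so that, for each locally closed piece $Z$, the complex
$R\Gamma_c(Z;\omega_V\otimes\Ec)$ vanishes below $\frac32k-3|I_0|$.

Put $n=2k$. Filter first by $j=\deg p$, where $x=pf$. For $j\le n$, separate off
the $x$ for which $f$ lies in the closure of the set of maps that do not land in
a line and fail to be $5n$-free with large monodromy. These pieces, and the
pieces with $j>n$, have dimension at most $2d+4-n$, by the count in
Proposition~\ref{prop:good}. They satisfy the required bound by \eqref{eq:depth}
and Lemma~\ref{lem:depth}(3).

Filter what remains by the number $s$ of ordinary zeros in $\C$. Let $Z$ be one
of the resulting pieces, and put $b=j-s$. We may assume that $s+b>k$. Let
$\tilde Z\to Z$ be the covering that orders those $s$ zeros. Homotopy orbits
under $\mathfrak S_s$ preserve vanishing below a given degree, so we may work on
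$\tilde Z$.

Let $V'$ be the analogue of $V$ in degree $d-s$. Let $W\subset V'\times\C^s$ be
the open set where the $z_r$ are distinct and outside $I_0$, and $x'(z_r)$ is
nonzero with image in $X_0$. Then $\tilde Z$ is the preimage in $W$ of a locally
closed set $Z'\subset V'$, and it maps to $V$ by $\iota$. Each zero of a point
$p'f$ of $Z'$ is multiple or lies in a finite set determined by $f$. Hence
$\dim Z'\le2(d-s-b)+4+b/2$, and so
\begin{equation}\label{eq:codim}
\operatorname{depth}V'-\dim Z'\ge\tfrac32b-3|I_0| .
\end{equation}

Lemma~\ref{lem:ordinary}, with $I_0\subset A$, says that near $\tilde Z$ the map
$\iota\colon W\to V$ is an immersion with transversal type $\prod Y_r$. The
pairing $\iota^!\Bbbk\otimes\iota^*\omega_V\to\omega_W$ therefore gives
\[
\iota^*\omega_V\simeq\omega_W\otimes\mathcal D,\qquad
\mathcal D=(\iota^!\Bbbk)^\vee .
\]
The homology sheaves of $\mathcal D$ are local systems with stalks
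$\bigotimes_rH_*(Y_r,Y_r\setminus0)$. This decomposition is canonical, since it
comes from the cup product of the local cohomology groups of the $s$ loci along
which a zero persists. The branches of $Y_r$ are oriented and labeled by lines.
So the $r$-th factor is the pullback of $\mathbb V$ in degree $1$ and of
$\mathbb L$ in degree $2$, along $z_r\mapsto f(z_r)$.

The fiber of $\tilde Z\to Z'$ over $p'f$ is $\Conf_s\Gamma$, where $\Gamma$ is
the complement of a finite set in $f^{-1}X_0\cap\C$. The sheaf $\Ec$ is constant
on this fiber. Since $f$ has large monodromy, $H_0(\Gamma;f^*\mathbb V)=0$. By
Lemma~\ref{lem:configuration}, a summand with $u$ factors equal to $\mathbb V$
contributes to $C_*(\Conf_s\Gamma;\mathcal D)$ only in degrees at least
\[
u+2(s-u)+u/2\ \ge\ \tfrac32s .
\]
Now $\omega_W$ is the pullback of $\omega_{V'}[2s]$. By the projection formula
and Poincar\'e duality on the fibers, the complex on $\tilde Z$ that we are
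estimating is $R\Gamma_c(Z';\omega_{V'}\otimes\mathcal R)$, where the stalks of
$\mathcal R$ vanish below $\frac32s$. By \eqref{eq:codim} and
Lemma~\ref{lem:depth}(3), it vanishes below $\frac32(s+b)-3|I_0|$, as required.
\end{proof}

\section{Convergence for continuous sections}\label{sec:continuous}

In this last section we prove Proposition~\ref{prop:continuous}. The argument is
the handle induction of Goodwillie and Weiss \cite{GW}. Let $E(K)$ be the cone of
$\theta_K$ for $Y=\Cc$.

\begin{lemma}\label{lem:discs}
Suppose $K$ is a finite disjoint union of closed discs, and every point of
$I_0\cap K$ is the center of a disc. Then $E(K)$ vanishes below $3k$.
\end{lemma}

\begin{proof}
Let $K_0$ be the set of centers. Then $\Bc_k(K_0)$ is the $(k-1)$-skeleton of a
simplex. For the full simplex, the analogue of $\theta_{K_0}$ is an equivalence
by Mayer--Vietoris. An omitted face $S$ contributes the complex
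\eqref{eq:stalk}, lowered by $|S|-1$ degrees. That complex is zero if $S$ meets
$I_0$. Otherwise it is $C_*(\Cc)\otimes C_*(\hat X,X^\circ)^{\otimes S}$, which
vanishes below $4|S|$. Since $|S|>k$, the complex $E(K_0)$ vanishes below $3k$.

It remains to see that $E(K)\simeq E(K_0)$. The inclusion $\Cc_K\to\Cc_{K_0}$ is
a weak equivalence. Stratify $\Bc_k(K)\setminus\Bc_k(K_0)$ by the size of the
support, and discard the measures whose support meets $I_0$, where $\Tc_\Cc$
vanishes. The homology sheaves of $\Tc_\Cc$ are locally constant on each stratum,
since a small disc can be replaced by any of its points without changing the
homotopy type of the spaces $\Cc_K$. Radial scaling exhibits each stratum as a
product with $(0,1]$, the last coordinate being the largest radius that occurs in
the support. So the strata have no compactly supported cohomology with
coefficients in $\Tc_\Cc$.
\end{proof}

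\begin{proof}[Proof of Proposition~\ref{prop:continuous}]
Let $K\subset\PP^1$ be a compact subsurface, and let $r$ be $1$ or $2$. Suppose
$A_0,\dots,A_k$ are open subsets of $K$ with disjoint closures missing $I_0$, and
that $K$ is obtained from each $K\setminus A_h$ by attaching $r$-handles. For
$J\subset\{0,\dots,k\}$, put $K^J=K\setminus\bigcup_{h\in J}A_h$.

A set of at most $k$ points misses some $A_h$. Hence the closed sets
$\Bc_k(K^{\{h\}})$ cover $\Bc_k(K)$, and the cube
$J\mapsto R\Gamma(\Bc_k(K^J);\Tc_\Cc)$ is cartesian. The cube
$J\mapsto\Cc_{K^J}$ is, up to homotopy, a cube of fiber products over its last
vertex. The fibers of its $k+1$ factors are products of copies of
$\Omega^rX^\circ$, and so are $(2-r)$-connected. The total cofiber of the cube of
chains therefore vanishes below $(4-r)(k+1)$. It follows that the total fiber of
$J\mapsto E(K^J)$ vanishes below $(3-r)(k+1)$. A homotopy limit over the nonempty
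$J$ loses at most $k$ degrees. Thus, if $E(K^J)$ vanishes below $m$ for all
nonempty $J$, then $E(K)$ vanishes below
\[
\min\bigl((3-r)(k+1),\ m-k\bigr).
\]

First let $K$ be the complement of a nonempty finite union of open discs with
disjoint closures missing $I_0$. Give it a decomposition into $0$-handles and
$1$-handles, with the points of $I_0$ as centers of distinct $0$-handles. Let
$A_h$ consist of a thin strip across every $1$-handle. By Lemma~\ref{lem:discs}
we may take $m=3k$, so $E(K)$ vanishes below $2k$. Finally let $K=\PP^1$, and let
the $A_h$ be small discs. We may now take $m=2k$ and $r=2$, so $E(\PP^1)$
vanishes below $k$.
\end{proof}

\begin{thebibliography}{BHMM94}

\bibitem[BBD82]{BBD}
A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers},
Ast\'erisque \textbf{100} (1982).

\bibitem[BHMM94]{BHMM}
C.~Boyer, J.~Hurtubise, B.~Mann, and R.~J. Milgram, \emph{The topology of the
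space of rational maps into generalized flag manifolds}, Acta Math.
\textbf{173} (1994).

\bibitem[BHM01]{BHM}
C.~Boyer, J.~Hurtubise, and R.~J. Milgram, \emph{Stability theorems for spaces of
rational curves}, Internat. J. Math. \textbf{12} (2001).

\bibitem[BS20]{BS}
T.~Browning and W.~Sawin, \emph{A geometric version of the circle method}, Ann.
of Math. \textbf{191} (2020).

\bibitem[Cam04]{Cam}
F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann.
Inst. Fourier \textbf{54} (2004).

\bibitem[CG72]{CG}
C.~H. Clemens and P.~Griffiths, \emph{The intermediate Jacobian of the cubic
threefold}, Ann. of Math. \textbf{95} (1972).

\bibitem[CJS00]{CJS}
R.~Cohen, J.~D.~S. Jones, and G.~Segal, \emph{Stability for holomorphic spheres
and Morse theory}, Contemp. Math. \textbf{258} (2000).

\bibitem[CS09]{CS}
I.~Coskun and J.~Starr, \emph{Rational curves on smooth cubic hypersurfaces},
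Int. Math. Res. Not. (2009).

\bibitem[DLTT25]{DLTT}
R.~Das, B.~Lehmann, S.~Tanimoto, and P.~Tosteson, \emph{Homological stability and
Manin's conjecture for rational curves on quartic del Pezzo surfaces},
arXiv:2506.17071.

\bibitem[DT24]{DT}
R.~Das and P.~Tosteson, \emph{Homology of spaces of curves on blowups}, preprint,
2024.

\bibitem[Dri02]{Dri}
V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem},
arXiv:math/0203263.

\bibitem[Gai13]{Gai}
D.~Gaitsgory, \emph{Contractibility of the space of rational maps}, Invent. Math.
\textbf{191} (2013).

\bibitem[GW99]{GW}
T.~Goodwillie and M.~Weiss, \emph{Embeddings from the point of view of immersion
theory, II}, Geom. Topol. \textbf{3} (1999).

\bibitem[Gue95]{Gue}
M.~Guest, \emph{The topology of the space of rational curves on a toric variety},
Acta Math. \textbf{174} (1995).

\bibitem[KZ24]{KZ}
S.~Kaliman and M.~Zaidenberg, \emph{Algebraic Gromov's ellipticity of cubic
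hypersurfaces}, preprint, 2024.

\bibitem[Kir86]{Kir}
F.~Kirwan, \emph{On spaces of maps from Riemann surfaces to Grassmannians and
applications to the cohomology of moduli of vector bundles}, Ark. Mat.
\textbf{24} (1986).

\bibitem[Kol96]{Kol}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[LRT23]{LRT}
B.~Lehmann, E.~Riedl, and S.~Tanimoto, \emph{Non-free sections of Fano
fibrations}, preprint, 2023.

\bibitem[LT19]{LT}
B.~Lehmann and S.~Tanimoto, \emph{Geometric Manin's conjecture and rational
curves}, Compos. Math. \textbf{155} (2019).

\bibitem[Man86]{Man}
Yu.~I. Manin, \emph{Cubic forms}, second edition, North-Holland, 1986.

\bibitem[Mil68]{Mil}
J.~Milnor, \emph{Singular points of complex hypersurfaces}, Princeton University
Press, 1968.

\bibitem[Seg74]{Seg74}
G.~Segal, \emph{Categories and cohomology theories}, Topology \textbf{13} (1974).

\bibitem[Seg79]{Seg79}
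G.~Segal, \emph{The topology of spaces of rational functions}, Acta Math.
\textbf{143} (1979).

\bibitem[Sta26]{RC}
\emph{Stability for holomorphic spheres in rationally connected varieties},
preprint, arXiv:2612.51002.

\bibitem[Tan26]{Tan}
S.~Tanimoto, \emph{Homological sieve and Manin's conjecture}, arXiv:2605.09896.

\bibitem[Vas92]{Vas}
V.~A. Vassiliev, \emph{Complements of discriminants of smooth maps: topology and
applications}, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
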